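# The sharp Buser inequality and monotonicity in $p$ of the spectrum of the $p$-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\lambda_k\le\frac{\pi^2}{4}h_k^2$ for every $k$ on closed weighted manifolds with nonnegative Ricci curvature, where $h_k$ is the $k$-th Cheeger constant. The inequality also holds for Neumann eigenvalues with convex boundary, for Dirichlet eigenvalues with mean convex boundary, and for log-concave measures. For $k=1$ it gives the optimal constant in Buser's inequality, and we characterize equality. It follows from a more general theorem: every variational eigenvalue of the $p$-Laplacian, normalized as on an interval, is nonincreasing in $p$. The limit $p\to\infty$ gives a sharp Zhong–Yang inequality for all eigenvalues.

## 1. Introduction

### Previous results

Buser [Bu] proved that a closed $n$-manifold with $\mathrm{Ric}\ge-\kappa$, $\kappa\ge0$, satisfies
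$$\lambda_1\le 10h^2+2\sqrt{(n-1)\kappa}\,h,$$
where $h$ is the Cheeger constant. Ledoux [Le] removed the dependence on the dimension, and Agol and Benson [Be] gave implicit improvements. The best explicit bounds I know of are due to De Ponti and Mondino [DM, Corollary 1.2]. For $\kappa=0$ they prove $\lambda_1\le Ch^2$ with $C\approx3.13$, and for $\kappa>0$ they prove
$$\lambda_1\le\max\{\tfrac{21}{10}\sqrt\kappa\,h,\ \tfrac{22}{5}h^2\}.\tag{1}$$
For higher eigenvalues and $\kappa=0$, Funano [F] proved $\lambda_k\le Ck^6h_k^2$. Liu [Liu] improved this to $Ck^2h_k^2$ and left the optimal order in $k$ open. E. Milman [M] showed that for $\kappa=0$ the $L^p$ Poincaré constants for different $p$ are equivalent, up to dimension-free factors.

Sharp constants were known for the first Dirichlet eigenvalue of Euclidean domains. Parini [P] proved $\lambda_1<\frac{\pi^2}{4}h^2$ for planar convex sets. Brasco [Bra] extended this to all dimensions, and Cont, Leonardi and Saracco [CLS] to certain nonconvex sets. Parini also conjectured a sharp comparison between the first eigenvalues of the $p$- and $q$-Laplacians on convex sets. Della Pietra [DP] recently proved it, using log-concavity of the first Dirichlet eigenfunction. That property is not available on closed manifolds, for Neumann conditions, or for higher eigenvalues.

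### Setting

Let $M$ be a smooth compact connected Riemannian $n$-manifold with a probability measure $d\mu=e^{-V}d\mathrm{vol}$, where $V$ is smooth. Integrals, norms and the divergence are taken with respect to $\mu$, and $\Delta=\operatorname{div}\nabla$. Let $\mathbf n$ be the outer normal. We assume
$$\mathrm{Ric}_V:=\mathrm{Ric}+\nabla^2V\ge-\kappa,\qquad\kappa\ge0,$$
and one of the following.

* **(N)** $\partial M$ is empty or convex. The closed or Neumann spectrum of $-\Delta$ is $0=\lambda_0<\lambda_1\le\cdots$. Put $\mathcal X=C^1(M)$, $\mathcal W^p=W^{1,p}(M)$ and $d=k+1$.
* **(D)** $\partial M\neq\emptyset$ is mean convex, that is, $\operatorname{tr}(\nabla\mathbf n|_{T\partial M})-\partial_{\mathbf n}V\ge0$. The Dirichlet spectrum is $0<\lambda_1\le\lambda_2\le\cdots$. Put $\mathcal X=\{u\in C^1(M):u|_{\partial M}=0\}$, $\mathcal W^p=W_0^{1,p}(M)$ and $d=k$.

Throughout, $k\ge1$. The perimeter $P(E)$ is the infimum of $\liminf\int|\nabla u_j|$ over sequences $u_j\in\mathcal X$ converging to $1_E$ in $L^1$. This is the usual weighted perimeter, with the part lying on $\partial M$ counted only in case (D). Define
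$$h_k=\inf\Big\{\max_{1\le i\le d}\frac{P(E_i)}{\mu(E_i)}:\ E_1,\dots,E_d\text{ disjoint},\ \mu(E_i)>0\Big\}.$$
In both cases $h_1=h$ is the classical Cheeger constant.

### New results

**Theorem 1 (sharp Buser inequality).**

1. In cases (N) and (D), for every $k\ge1$,
$$\lambda_k\le\frac{\pi^2}{4}h_k^2+\frac{\pi^2}{2}\kappa .$$
2. If $\kappa=0$ and equality holds, then $|\nabla\phi|^2+\lambda_k\phi^2$ is constant for some $\lambda_k$-eigenfunction $\phi$. In case (N) with $k=1$, this condition is also sufficient.
3. If $M$ is closed, then $\lambda_1\le\frac{\pi^2}{4}h^2+\pi\sqrt\kappa\,h$.
4. Every probability measure on $\mathbb R^n$ with log-concave density satisfies $\lambda_k\le\frac{\pi^2}{4}h_k^2$ for all $k$. This includes the Neumann problem on every bounded convex domain.

The constant $\pi^2/4$ in part 1 is optimal for every $k$ and $n$, in both cases. Indeed, on $[0,1]\times\Sigma$, with $\Sigma$ a small flat torus, $\lambda_k=\pi^2k^2$ and the nodal domains give $h_k\le2k$. Among closed manifolds, every flat torus gives equality for $k=1$. The coefficients of the terms containing $\kappa$ are not claimed to be optimal.

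Theorem 1 comes from a statement about the $p$-Laplacian. The *genus* $\gamma(A)$ of a compact symmetric set $A\not\ni0$ in a Banach space is the least $j$ for which there is an odd continuous map $A\to\mathbb R^j\setminus\{0\}$. For $1\le p<\infty$, put
$$R_p(u)=\frac{\|\nabla u\|_p}{\|u\|_p},\qquad \Lambda_k(p)=\inf_A\max_{u\in A}R_p(u).$$
Here $A$ ranges over the compact symmetric subsets of $\mathcal X\setminus\{0\}$ with $\gamma(A)\ge d$, which we call *competitors*. For $p>1$, $\Lambda_k(p)^p$ is the usual $k$-th variational eigenvalue of the $p$-Laplacian (see Section 4), and $\Lambda_k(2)^2=\lambda_k$. Let
$$\pi_p=\frac{2\pi(p-1)^{1/p}}{p\sin(\pi/p)},\qquad\pi_1=2,\qquad N_k(p)=\frac{\Lambda_k(p)}{\pi_p}.$$
Then $\pi_2=\pi$, and $\pi_p\to2$ as $p\to1$ or $p\to\infty$.

**Theorem 2 (monotonicity).** In cases (N) and (D), for every $k\ge1$, the function
$$p\longmapsto N_k(p)^2+\frac{\kappa}{p}$$
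is nonincreasing on $[1,\infty)$. If $\kappa=0$ and $N_k$ takes the same value $N$ at two exponents, then $\lambda=\pi^2N^2$ is an eigenvalue of $-\Delta$, with an eigenfunction $\phi$ for which $|\nabla\phi|^2+\lambda\phi^2$ is constant.

The inequality conjectured by Parini and proved in [DP] corresponds to case (D) with $k=1$ and $M$ a convex Euclidean domain. Parini's other question, whether the square minimizes $\lambda_1/h^2$, is not addressed here.

**Corollary 3 (Zhong–Yang inequality for all eigenvalues).** In case (N), suppose that $M$ is covered by $k$ arbitrary sets of diameter at most $D$. Then $N_k(p)^2\ge D^{-2}-\kappa/p$ for all $p$. In particular, if $\kappa=0$,
$$\lambda_k\ge\pi^2/D^2 .$$

An interval gives equality for every $k$. For $k=1$ and $\kappa=0$ this is the inequality of Payne–Weinberger and Zhong–Yang, extended to $p\neq2$ by Valtorta [V].

**Corollary 4 (slabs are optimal bisections of every flat torus).** Let $M=\mathbb R^n/\Gamma$ with normalized volume, and let $\xi$ be a shortest nonzero vector of the dual lattice. Then
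$$P(E)\ge4|\xi|\min\{\mu(E),1-\mu(E)\}$$
for all $E$, with equality for $E=\{\sin(2\pi\xi\cdot x)>0\}$.

This follows at once from Theorem 1, since $\lambda_1=4\pi^2|\xi|^2$. For the cubic lattice it goes back to Hadwiger [H].

**Method.** We bound the derivative of $q\mapsto R_q(u)/\pi_q$ at $q=p$ for an arbitrary $p$-eigenfunction $u$, which may change sign. To do so we test the Bochner identity for the unit normal of the level sets of $u$ against a weight depending on $u/|\nabla u|$. The weight is chosen so that the terms linear in the mean curvature of the level sets cancel and the quadratic term has a favorable sign. No convexity of the level sets is needed.

## 2. The weight

Fix $1<p<\infty$ and write $t^{[r]}=|t|^r\operatorname{sgn}t$. For $y\in\mathbb R$ put
$$m=1+|y|^p,\qquad a=m-ym'=1-(p-1)|y|^p,\qquad z=\frac ym,$$
so that $z'=a/m^2$. On $(0,\infty)$, the function $z$ increases up to $y_*=(p-1)^{-1/p}$ and then decreases to $0$. Its maximum is $z_*=(p-1)^{1-1/p}/p$. Put
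$$\ell=\int_0^\infty\frac{dy}{m}=\int_0^1\frac{dt}{(1-t^p)^{1/p}}=\frac{\pi}{p\sin(\pi/p)}.$$
Since $\int_0^\infty a\,m^{-2}dy=0$ and $a=p-(p-1)m$, the measure
$$d\sigma=\frac{p}{(p-1)\ell}\,\frac{dy}{m^2}$$
is a probability measure on $(0,\infty)$, and $\int y^p\,d\sigma=y_*^p$. Define two operators:
$$\mathcal DF=mF'-m'F=m^2(F/m)',\qquad\mathcal TF=F-yF'.$$
Call $\Phi\in C^1[0,\infty)$ *admissible* if it is concave, nondecreasing, nonconstant and eventually constant.

**Lemma 5.** Let $\Phi$ be admissible, put $\eta(y)=\Phi(|y|^p)$, and suppose $\int\eta\,d\sigma=0$. There are $f,\omega\in C^1(\mathbb R)$, with $f(0)=0$, such that:

* (i) $\mathcal Df=\eta$ and $\mathcal D\omega=\mathcal Tf$;
* (ii) $Q:=\mathcal T\omega>0$ and $\omega>0$ on $\mathbb R$;
* (iii) $\omega$ and $(f-y^{[p-1]}\omega)^2/\omega$ are bounded;
* (iv) $\omega\le\dfrac{2(p-1)^{2-1/p}\ell}{p^2}\,m\displaystyle\int\eta_+\,d\sigma$.

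*Proof.* Define
$$G(y)=\int_0^y\frac{\eta}{m^2},\qquad K(y)=2\int_y^\infty\frac{z\eta}{m^2},\qquad f=mG,\qquad\omega=yG+mK.$$
Then $G$ and $f$ are odd, $K$ and $\omega$ are even, and $G(\infty)=0$. Clearly $\mathcal Df=\eta$ and $\mathcal Tf=aG-z\eta$. Also
$$\mathcal D\omega=m^2(zG+K)'=aG+z\eta-2z\eta.$$
This proves (i). Similarly,
$$Q=-y^2G'+aK-ymK'=aK+z^2\eta .$$
By parity it suffices to consider $y\ge0$. Write $x=y^p$ and $x_*=y_*^p$. Since $\Phi$ is not affine, Jensen's inequality gives $\Phi(x_*)>0$.

*Positivity of $K(0)$.* For $0<t<z_*$, the set $J_t=\{z>t\}$ is an interval $(y_1,y_2)$, and
$$\int_{J_t}a\,m^{-2}dy=z(y_2)-z(y_1)=0.$$
So the $\sigma$-average of $x$ equals $x_*$ both on $J_t$ and on its complement. Let $L$ be the affine function that agrees with $\Phi$ at $y_1^p$ and $y_2^p$. By concavity, $\Phi(x)\ge L(x)$ on $J_t$ and $\Phi(x)\le L(x)$ off $J_t$. Hence the average of $\eta$ on $J_t$ is at least $L(x_*)$, and its average off $J_t$ is at most $L(x_*)$.

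The total integral is zero, so $\int_{J_t}\eta\,d\sigma\ge0$. The inequality is strict for $t$ near $z_*$, because $\eta(y_*)>0$. Integrating in $t$ gives $\int z\eta\,d\sigma>0$, that is, $K(0)>0$.

*Positivity of $Q$.* For $y\ne y_*$,
$$(Q/a)'=K'+2zz'\eta/a+z^2(\eta/a)'=z^2(\eta/a)'.$$
Since $a=(p-1)(x_*-x)$, concavity gives
$$\frac{d}{dx}\frac{\Phi}{a}=\frac{p-1}{a^2}\big(\Phi(x)+\Phi'(x)(x_*-x)\big)\ge\frac{p-1}{a^2}\Phi(x_*)>0.$$
Thus $Q/a$ is strictly increasing on each side of $y_*$. On $[0,y_*)$ we have $a>0$ and $Q/a\ge K(0)>0$. On $(y_*,\infty)$ we have $a<0$, and $Q/a<0$ because $Q/a\to0$ at infinity. Finally, $Q(y_*)=z_*^2\Phi(x_*)>0$. So $Q>0$ everywhere.

*The remaining claims.* For large $y$, $\eta$ equals a constant $c>0$. Hence
$$G\sim-\frac{c\,y^{1-2p}}{2p-1},\qquad K\sim\frac{2c\,y^{2-3p}}{3p-2},\qquad\omega\sim\frac{cp\,y^{2-2p}}{(2p-1)(3p-2)},\qquad f=O(y^{1-p}).$$
We have $(\omega/y)'=-Q/y^2<0$, $\omega/y\to0$ at infinity, and $\omega(0)=K(0)>0$. So $\omega>0$, which completes (ii). The asymptotics then give (iii).

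Since $\eta$ is nondecreasing on $[0,\infty)$ with mean zero, $G\le0$ there. Therefore $\omega\le mK\le2z_*m\int_0^\infty\eta_+m^{-2}dy$, which is (iv). ∎

We also need three numerical facts:
$$p\,\frac{d}{dp}\log\pi_p=-\frac{\log(p-1)}{p}-1-\int\log y\,d\sigma,\tag{2}$$
$$\int\Big(\log y-\int\log y\,d\sigma\Big)_+d\sigma\le1,\qquad\pi_p\ge2.\tag{3}$$
To check them, put $\theta=1/p$. For $t$ near $0$, the beta integral gives
$$\int y^t\,d\sigma=\frac{\Gamma(\theta+\theta t)\,\Gamma(2-\theta-\theta t)}{\Gamma(\theta)\,\Gamma(2-\theta)}.$$
So $\log y$ has mean $-\frac\pi p\cot\frac\pi p-\frac1{p-1}$, and (2) follows by differentiating the formula for $\pi_p$. The variance of $\log y$ is
$$\sum_{j\ge0}\Big(\frac{\theta^2}{(j+\theta)^2}+\frac{\theta^2}{(j+2-\theta)^2}\Big)\le2\sum_{j\ge0}\frac1{(j+1)^2}<4 .$$
The integral in (3) is at most half the standard deviation, hence at most $1$. Finally, $\pi_p=2\pi\theta^{1-\theta}(1-\theta)^\theta/\sin\pi\theta$ and $\sin\pi\theta\le\pi\min(\theta,1-\theta)$, so $\pi_p\ge2$.

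## 3. An inequality for all eigenfunctions

A *$p$-eigenfunction* is a nonzero $u\in\mathcal X$ such that, for some $\lambda$,
$$\int|\nabla u|^{p-2}\langle\nabla u,\nabla\varphi\rangle=\lambda\int u^{[p-1]}\varphi\qquad\text{for all }\varphi\in\mathcal W^p.$$

We use the following standard regularity theorem [T, Lie]. A bounded weak solution of $\operatorname{div}(|\nabla v|^{p-2}\nabla v)=F\in L^\infty$, with homogeneous Dirichlet or Neumann condition, lies in $C^{1,\alpha}(M)$. The exponent and the norm are controlled by $(M,\mu)$, $p$ and bounds for $\|v\|_\infty$ and $\|F\|_\infty$.

Where the gradient of an eigenfunction is nonzero, its equation is locally uniformly elliptic with Hölder data. By Schauder theory the eigenfunction is $C^2$ there, up to the boundary.

Put $I(q,u)=(R_q(u)/\pi_q)^2$.

**Proposition 6.** Let $u$ be a nonconstant $p$-eigenfunction, $1<p<\infty$. Then
$$\partial_qI(p,u)\le\kappa/p^2 .$$
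If $\kappa=0$ and equality holds, then $\nu=\nabla u/|\nabla u|$ satisfies $\nabla\nu=0$ and $\operatorname{div}\nu=0$ on $O=\{\nabla u\ne0\}$.

*Proof.* Both sides scale in the same way when the metric is rescaled. We may therefore assume $\lambda=p-1$, so that $I(p,u)=(2\ell)^{-2}$.

**Step 1: pointwise identities.** On $O$ put
$$g=|\nabla u|,\qquad y=\frac ug,\qquad H=\operatorname{div}\nu,\qquad\beta=\frac H{p-1},\qquad\frac{\nabla g}{g}=s\nu+\tau\quad\text{with }\tau\perp\nu.$$
Then $\nabla_\nu\nu=\tau$ and $\operatorname{tr}((\nabla\nu)^2)=|B|^2$, where $B$ is the second fundamental form of the level set of $u$. The equation $\operatorname{div}(g^{p-1}\nu)=-(p-1)u^{[p-1]}$ gives
$$s=-\beta-y^{[p-1]},\qquad\partial_\nu y=1-ys=m+\beta y.\tag{4}$$
Also $\langle\nabla y,\tau\rangle=-y|\tau|^2$. Hence, for $F\in C^1(\mathbb R)$,
$$\operatorname{div}\big(g^pF(y)\nu\big)=g^p(\mathcal DF-\beta\,\mathcal TF),\tag{5}$$
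$$\langle\nabla(g^pF(y)),\tau\rangle=g^p\big((p-1)F+\mathcal TF\big)|\tau|^2.\tag{6}$$

**Step 2: the Bochner identity.** For a smooth vector field $Y$, let $W=(\operatorname{div}Y)Y-\nabla_YY$. Then
$$\operatorname{div}W=(\operatorname{div}Y)^2-\operatorname{tr}((\nabla Y)^2)-\mathrm{Ric}_V(Y,Y).$$
Multiply by $\varphi\in C^1_c(O)$, whose support may meet $\partial M$, and integrate by parts. The resulting identity, including its boundary term, contains only first derivatives of $Y$. By approximation it holds for the $C^1$ field $Y=\nu$, for which $W=H\nu-\tau$.

On $O\cap\partial M$ we have $\langle W,\mathbf n\rangle\ge0$. Indeed, in case (N) the field $\nu$ is tangent to $\partial M$, so $\langle W,\mathbf n\rangle=\langle\nabla_\nu\mathbf n,\nu\rangle\ge0$. In case (D) we have $\nu=\pm\mathbf n$, so $\langle W,\mathbf n\rangle$ is the weighted mean curvature of $\partial M$. Thus, for $\varphi\ge0$,
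$$0\le\int\Big(H\operatorname{div}(\varphi\nu)-\langle\nabla\varphi,\tau\rangle-\varphi|B|^2+\kappa\varphi\Big).\tag{7}$$

**Step 3: concave functions of $|y|^p$.** Let $\eta,f,\omega,Q$ be as in Lemma 5. Choose a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,\varepsilon]$, $\chi=1$ on $[2\varepsilon,\infty)$ and $\chi'\le2/\varepsilon$. We have
$$\int\operatorname{div}\big(\chi(g)g^pf(y)\nu\big)=0,$$
because on $\partial M$ either $\nu\perp\mathbf n$ or $f(y)=f(0)=0$. Add this identity to (7) with $\varphi=\chi(g)g^p\omega(y)/(p-1)$, and use (5) and (6).

The terms $\beta\,\mathcal D\omega$ and $-\beta\,\mathcal Tf$ cancel by Lemma 5(i). Dropping some nonpositive multiples of $|\tau|^2$, we obtain
$$0\le\int\chi g^p\Big(\eta+\frac{\kappa\omega}{p-1}-Q\beta^2-\omega|\tau|^2-\frac{\omega|B|^2}{p-1}\Big)+\int\chi'g^{p+1}s(f+\beta\omega).$$
By (4) and Lemma 5(iii),
$$s(f+\beta\omega)=s(f-y^{[p-1]}\omega)-\omega s^2\le\frac{(f-y^{[p-1]}\omega)^2}{4\omega}\le C.$$
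So the last integral is at most $C'\varepsilon^p$.

Let $\mathbb E$ denote expectation for the probability measure $g^pd\mu/\int g^p$ on $O$. Letting $\varepsilon\to0$ and using Fatou's lemma gives
$$0\le\mathbb E\Big[Q\beta^2+\omega|\tau|^2+\frac{\omega|B|^2}{p-1}\Big]\le\mathbb E\,\eta(y)+\frac{\kappa}{p-1}\mathbb E\,\omega(y).\tag{8}$$
Since $\int g^p=(p-1)\int|u|^p$, we have $\mathbb E\,m(y)\le p/(p-1)$. Lemma 5(iv) now gives
$$\mathbb E\,\eta(y)\ge-\frac{2\ell\kappa}{p(p-1)^{1/p}}\int\eta_+\,d\sigma=-\frac{\kappa}{p\,\pi_p\,I(p,u)}\int\eta_+\,d\sigma.\tag{9}$$

**Step 4: the logarithm.** Test the eigenvalue equation with $u\log(|u|+\delta)$ and let $\delta\downarrow0$. Since $g=0$ a.e. on $\{u=0\}$, monotone convergence yields
$$1+\mathbb E\log|u|=\frac{\int|u|^p\log|u|}{\int|u|^p}.\tag{10}$$
In particular, $\log|y|$ is $\mathbb E$-integrable.

Let $\Phi_0(x)=1-(1-x)_+^2$. Frullani's formula gives
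$$\log x=\int_0^\infty\big(\Phi_0(tx)-\Phi_0(t)\big)\frac{dt}t,\tag{11}$$
and for fixed $x$ the integrand has constant sign. The integrals over $[1/j,j]$, $j\ge2$, are admissible functions of $x$. They converge to $\log x$ and are dominated by $|\log x|$. Subtract their $\sigma$-means, apply (9), and pass to the limit. Dividing by $p$ and using (3), we get
$$\mathbb E\log|y|-\int\log y\,d\sigma\ge-\frac{\kappa}{2p\,I(p,u)}.\tag{12}$$

**Step 5: conclusion.** Direct differentiation and (10) give
$$p\,\partial_q\log R_q(u)\big|_{q=p}=-\log R_p(u)+\mathbb E\log g-\frac{\int|u|^p\log|u|}{\int|u|^p}=-\frac{\log(p-1)}p-1-\mathbb E\log|y|.$$
Subtracting (2) and using (12),
$$\partial_qI(p,u)=-\frac{2I(p,u)}p\Big(\mathbb E\log|y|-\int\log y\,d\sigma\Big)\le\frac\kappa{p^2}.$$

Suppose that $\kappa=0$ and equality holds. By (11) and Fubini's theorem,
$$\int_0^\infty\Big(\mathbb E\,\Phi_0(t|y|^p)-\int\Phi_0(ty^p)\,d\sigma\Big)\frac{dt}t=0.$$
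The integrand is nonnegative by (8), so it vanishes for some $t$. For that $t$, inequality (8) and the strict positivity of $Q$ and $\omega$ force $\beta=0$, $\tau=0$ and $B=0$ on $O$. ∎

## 4. Proof of Theorem 2

We use three standard properties of the genus.

* It does not decrease under odd continuous maps that avoid $0$.
* The unit sphere of a $d$-dimensional space has genus $d$.
* A compact symmetric set not containing $0$ has a neighborhood of the same genus. Consequently, a decreasing intersection of such sets of genus at least $d$ has genus at least $d$.

The sphere in the span of the first $d$ Laplace eigenfunctions is a competitor. Every competitor contains a function orthogonal to the first $d-1$ eigenfunctions. Hence $\Lambda_k(2)^2=\lambda_k$.

For $1<p<\infty$ and $c\ge0$, let
$$\mathcal B_c=\{u\in\mathcal W^p:\ \|u\|_p=1,\ \|\nabla u\|_p\le c\},$$
regarded as a compact subset of $L^p$.

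**Lemma 7.** Let $1<p<\infty$.

* (a) $\Lambda_k(p)\le c$ if and only if $\gamma(\mathcal B_c)\ge d$. In particular, $\Lambda_k(p)>0$.
* (b) There is a competitor $A$ with $\max_AR_p=\Lambda_k(p)$ such that every maximizer of $R_p$ on $A$ is a $p$-eigenfunction.
* (c) $\Lambda_k(p)\le\liminf_{q\uparrow p}\Lambda_k(q)$.

Part (a) also shows that allowing compact subsets of $\mathcal W^p$ as competitors, as is customary, gives the same $\Lambda_k(p)$. The proof uses inverse iteration, as in [HL]. Continuity results like (c) appear in [CD].

*Proof.* Write $[v]^p=\|\nabla v\|_p^p+\|v\|_p^p$. For $u\in\mathcal B_c$, let $v$ be the unique minimizer of $\frac1p[v]^p-\int u^{[p-1]}v$ in $\mathcal W^p$. It solves
$$-\operatorname{div}(|\nabla v|^{p-2}\nabla v)+v^{[p-1]}=u^{[p-1]}.$$
Testing with $u$ and with $v$ gives
$$1\le[v]^{p-1}[u],\qquad[v]^p=\int u^{[p-1]}v\le\|v\|_p.\tag{13}$$
So $\|v\|_p$ is bounded below by a positive constant on $\mathcal B_c$. The function $Su=v/\|v\|_p$ satisfies
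$$[Su]\le[v]^{1-p}\le[u],$$
that is, $R_p(Su)\le R_p(u)$. Equality forces equality in the last Hölder inequality in (13). In that case $v$ is a positive multiple of $u$, so $Su=u$ and $u$ solves the eigenvalue equation. The map $S:\mathcal B_c\to\mathcal B_c$ is odd. It is continuous by compactness and uniqueness of the minimizer.

For $r\ge p$, testing with $v\min(|v|,T)^{r-p}$ and letting $T\to\infty$ gives $[\,|v|^{r/p}]^p\le C_r\|u\|_r^r$. By Sobolev's inequality, $\|Su\|_{\vartheta r}\le C_r'\|u\|_r$, with $\vartheta>1$ independent of $r$. After finitely many iterations of $S$, the right-hand side of the equation is therefore bounded in $L^{n+1}$. The standard De Giorgi–Moser estimate bounds the next iterate in $L^\infty$. The regularity theorem of Section 3 bounds the one after that in $C^{1,\alpha}(M)$. So for some $J\ge1$, the map $S^J:\mathcal B_c\to\mathcal X\setminus\{0\}$ has relatively compact image in $C^1$, and hence is continuous into $C^1$.

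(a) If $\gamma(\mathcal B_c)\ge d$, then $S^J(\mathcal B_c)$ is a competitor, so $\Lambda_k(p)\le c$. Conversely, let $\Lambda_k(p)\le c$. Normalizing competitors in $L^p$ shows $\gamma(\mathcal B_{c'})\ge d$ for all $c'>c$, and we take the intersection. Positivity follows from $\gamma(\mathcal B_0)<d$.

(b) Take $c=\Lambda_k(p)$ and $A=S^J(\mathcal B_c)$. A maximizer has the form $Su$ with $u\in\mathcal B_c$, and $c=R_p(Su)\le R_p(u)\le c$. So it is an eigenfunction.

(c) Let $c$ exceed the lower limit, and choose $q_j\uparrow p$ with $\Lambda_k(q_j)<c$. Consider the sets
$$\{u\in\mathcal W^{q_j}:\ \|u\|_p=1,\ \|\nabla u\|_{q_j}\le c\}.$$
They are compact in $L^p$ for large $j$. Because $\mu$ is a probability measure, they decrease with $j$, and each contains a normalized competitor. Their intersection is $\mathcal B_c$; in case (D) this uses the characterization of $W^{1,p}_0$ by zero trace. Now apply (a). ∎

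### Monotonicity

Fix $p>1$ and let $A$ be as in Lemma 7(b). Choose $q_j\downarrow p$ realizing the upper right Dini derivative $D^+(N_k^2)(p)$. Let $u_j$ maximize $R_{q_j}$ on $A$. Along a subsequence, $u_j\to u$ in $C^1$. Since $R_{q_j}\to R_p$ uniformly on $A$, the limit $u$ maximizes $R_p$ on $A$. It is therefore a nonconstant $p$-eigenfunction. Moreover,
$$N_k(q_j)^2-N_k(p)^2\le I(q_j,u_j)-I(p,u_j).$$
The function $\partial_qI$ is continuous near $(p,u)$ in $(1,\infty)\times C^1(M)$. The mean value theorem and Proposition 6 give
$$D^+(N_k^2)(p)\le\partial_qI(p,u)\le\kappa/p^2.\tag{14}$$

So $\Psi(p)=N_k(p)^2+\kappa/p$ satisfies $D^+\Psi\le0$ at every $p>1$. By Lemma 7(c), it is lower semicontinuous from the left. Fix $p_0>1$ and $\varepsilon>0$. The maximal interval starting at $p_0$ on which $\Psi(p)\le\Psi(p_0)+\varepsilon(p-p_0)$ cannot have a finite right endpoint. Hence $\Psi$ is nonincreasing on $(1,\infty)$.

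Finally, $\Lambda_k$ is an infimum of continuous functions of $p\in[1,\infty)$. Thus $\limsup_{p\downarrow1}\Psi(p)\le\Psi(1)$, and monotonicity extends to $p=1$.

### Rigidity

Let $\kappa=0$, and suppose that $N_k=N$ at two exponents. Choose $p$ strictly between them. Then equality holds in (14) for an eigenfunction $u$ with $I(p,u)=N^2$. Rescale as in Proposition 6, so that $N=1/(2\ell)$. On $O$ we have $\nabla\nu=0$ and $\operatorname{div}\nu=0$. By (4),
$$\nabla g^p=-\nabla|u|^p,\qquad\nabla g^{p-1}=-(p-1)u^{[p-1]}\nu\qquad\text{on }O.$$

We use an elementary fact. Suppose a continuous function or vector field vanishes off an open set, and is $C^1$ with bounded derivative on that set. Then it is Lipschitz, and its derivative vanishes a.e. off the set.

Applied to $g^p$, this shows that $g^p+|u|^p$ is constant on $M$. Normalize the constant to be $1$, so that $O=\{|u|<1\}$. Applied to $g^{p-1}\nu$, and combined with the eigenvalue equation, it shows that $u=0$ a.e. off $O$. So $M\setminus O$ is a null set.

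Define
$$w=\int_0^u(1-|t|^p)^{-1/p}dt\in[-\ell,\ell],\qquad\phi=\sin(\pi Nw).$$
On $O$ we have $\nabla w=\nu$. Hence $\nabla\phi=\pi N\cos(\pi Nw)\nu$ and $\Delta\phi=-\pi^2N^2\phi$ there. Apply the same fact to $\phi\mp1$ near $\{u=\pm1\}$, and to the field $\cos(\pi Nw)\nu$ extended by zero. It shows that $\phi\in C^{1,1}(M)$.

The function $\phi$ inherits the boundary condition of $u$. So it is a Laplace eigenfunction with eigenvalue $\pi^2N^2$, and $|\nabla\phi|^2+\pi^2N^2\phi^2=\pi^2N^2$. ∎

## 5. The endpoints

### Proof of Theorem 1, parts 1–3

Let $E_1,\dots,E_d$ be disjoint sets of positive measure and finite perimeter, and let $0<\varepsilon<\min_i\mu(E_i)$. Choose $u_i\in\mathcal X$ with $\|u_i-1_{E_i}\|_1\le\varepsilon$ and $\|\nabla u_i\|_1\le P(E_i)+\varepsilon$. For $u=\sum t_iu_i$,
$$\|\nabla u\|_1\le\sum|t_i|(P(E_i)+\varepsilon),\qquad\|u\|_1\ge\sum|t_i|(\mu(E_i)-\varepsilon).$$
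So the unit sphere in the span of the $u_i$ is a competitor, and letting $\varepsilon\to0$ gives $\Lambda_k(1)\le h_k$. By Theorem 2,
$$\frac{\lambda_k}{\pi^2}+\frac\kappa2\le N_k(1)^2+\kappa\le\frac{h_k^2}4+\kappa .$$
This proves part 1.

If $\kappa=0$ and equality holds, then $N_k(1)=N_k(2)$, and Theorem 2 supplies $\phi$. Conversely, in case (N), suppose that a $\lambda_1$-eigenfunction satisfies $|\nabla\phi|^2=\lambda_1(1-\phi^2)$. Testing its equation with $\phi^{j+1}$ gives
$$(j+2)\int\phi^{j+2}=(j+1)\int\phi^j\qquad(j\ge0).$$
Since also $\int\phi=0$, the function $\phi$ has the moments, and hence the law, of the sine of a uniform angle. So $E=\{\phi>0\}$ has measure $1/2$, and $\int_E\phi=1/\pi$. The divergence theorem gives $\sqrt{\lambda_1}\,P(E)=\lambda_1/\pi$. Thus $h\le2\sqrt{\lambda_1}/\pi$, and equality holds. This proves part 2.

For part 3, if $\sqrt\kappa\le2h/\pi$, then $\frac{\pi^2}2\kappa\le\pi\sqrt\kappa\,h$ and part 1 applies. Otherwise
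$$\tfrac{22}5h^2\le\tfrac{\pi^2}4h^2+2h^2\le\tfrac{\pi^2}4h^2+\pi\sqrt\kappa\,h,$$
and (1) applies. ∎

### Proof of Corollary 3

Let $U_1,\dots,U_k$ be the covering sets, which we may take to be nonempty. By Theorem 2, $\Lambda_k(p)$ has a finite limit $c$ as $p\to\infty$, and $N_k(p)^2+\kappa/p\ge c^2/4$ for all $p$. The map
$$u\longmapsto\big(\sup_{U_i}u+\inf_{U_i}u\big)_{i=1}^k\in\mathbb R^k$$
is odd and continuous in the uniform norm. It therefore vanishes at some element $u_p$ of the optimal competitor, whose genus is at least $k+1$.

Normalize $\|u_p\|_\infty=1$, so that $\|\nabla u_p\|_p\le\Lambda_k(p)$. By Morrey's embedding, a subsequence converges uniformly, as $p\to\infty$, to a $c$-Lipschitz function $u$. It satisfies $\|u\|_\infty=1$ and $\sup_{U_i}u=-\inf_{U_i}u$ for each $i$. On some $U_i$ its oscillation is then $2$, so $cD\ge2$. ∎

## 6. Log-concave measures

We prove part 4 of Theorem 1. Let $d\mu=e^{-V}dx$ on an open convex set $U\ni0$, with $V$ convex, and put $V=\infty$ off $U$. Here $\lambda_k(\mu)$ is the min–max value of $\int|\nabla f|^2/\int f^2$ over $(k+1)$-dimensional subspaces of
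$$H^1(\mu)=\{f\in H^1_{\rm loc}(U):\ f,|\nabla f|\in L^2(\mu)\}.$$
The constant $h_k(\mu)$ is defined using $k+1$ sets and the weighted perimeter relative to $U$.

Exhaust $U$ by an increasing sequence of smooth convex bodies $M_j\subset U$ containing $0$ in their interiors. On $M_j$, the function $V$ is a uniform limit of smooth convex functions. So part 1 applies, with $\kappa=0$, to the normalized restriction $\mu_j$. Intersecting sets with $M_j$ shows $\limsup h_k(\mu_j)\le h_k(\mu)$. It remains to prove
$$\lambda_k(\mu)\le\lambda:=\liminf_j\lambda_k(\mu_j).$$
Since $e^{-V}$ is log-concave and integrable, $V$ is bounded below and $\alpha=\liminf_{|x|\to\infty}V(x)/|x|\in(0,\infty]$.

**Step 1: $\lambda_k(\mu)\le\alpha^2/4$.** This is Brooks's argument [Bro]. Suppose $\alpha<b'<b$, and choose $|x_i|\to\infty$ with $V(x_i)\le b'|x_i|$. By convexity, $V\le b'|x_i|/2+C$ on a ball of fixed radius about $x_i/2$. Hence $\int e^{b|x|}d\mu=\infty$.

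The functions $e^{b\min(|x|,T)/2}$, normalized in $L^2(\mu)$, therefore tend weakly to zero as $T\to\infty$. Their Rayleigh quotients are at most $b^2/4$. So the bottom of the essential spectrum, and with it every min–max value, is at most $b^2/4$. Let $b\downarrow\alpha$.

We may now assume that $\lambda<b^2/4$ for some $0<b<\alpha$.

**Step 2: a uniform Hardy inequality.** We claim that there are a compact set $L\subset U$ and a constant $C$ such that, for large $j$ and all $f\in H^1(M_j)$,
$$\frac{b^2}4\int_{M_j}f^2\le\int_{M_j}|\nabla f|^2+C\int_Lf^2.\tag{15}$$
If $Z=\zeta(x)x$ with $\zeta\ge0$ Lipschitz, then $\int_{M_j}\operatorname{div}(f^2Z)\ge0$. Hence
$$\int_{M_j}(-\operatorname{div}Z-|Z|^2)f^2\le\int_{M_j}|\nabla f|^2.$$
Convexity gives $x\cdot\nabla V\ge V(x)-V(0)$ a.e. So $x\cdot\nabla V$ is bounded below. We can also choose $R$ such that $\partial_rV-(n-1)/r\ge b$ a.e. in $U\cap\{r>R\}$, where $r=|x|$. Let $\rho$ be the Minkowski functional of $U\cap\{r<R\}$, and put
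$$\zeta=\frac{b}{2\max(r,R)}+\min\Big\{1,\frac{(1-\rho)_+}\delta\Big\}.$$
On $U\cap\{r>R\}$ we have $-\operatorname{div}Z-|Z|^2\ge b^2/4$. On $\{\rho<1\}$, since $x\cdot\nabla\rho=\rho$,
$$-\operatorname{div}Z-|Z|^2\ge\frac{1-\delta}\delta\,1_{\{\rho>1-\delta\}}-C_1,$$
with $C_1$ independent of $\delta$. For small $\delta$ this proves (15), with $L=\{\rho\le1-\delta\}$.

**Step 3: passage to the limit.** Take a subsequence with $\lambda_k(\mu_j)\to\lambda$. Let $u_{j,0},\dots,u_{j,k}$ be the first eigenfunctions on $M_j$, orthonormal in $L^2(M_j,\mu)$. Extend them and their gradients by zero. Along a further subsequence, the eigenvalues converge, the functions and their gradients converge weakly in $L^2(\mu)$, and the functions converge strongly in $L^2(L,\mu)$.

The limits $u_0,\dots,u_k$ lie in $H^1(\mu)$ and solve the weak eigenvalue equation for $\mu$, with eigenvalues at most $\lambda$. By (15),
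$$C\int_L\Big(\sum t_iu_i\Big)^2\ge\Big(\frac{b^2}4-\lambda\Big)\sum t_i^2 .$$
So they are linearly independent, and $\lambda_k(\mu)\le\lambda$. ∎
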